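\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QZ}{\mathbb{Q}_2/\mathbb{Z}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\DM}{DM^{\mathrm{eff}}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\EM}{EM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator{\hocofib}{hocofib}

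\title[$SK_1$ in cohomological dimension three]{On $SK_1$ of algebras of
exponent two in cohomological dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a field of characteristic not $2$ and of cohomological
$2$-dimension at most $3$. We show that $SK_1(A)=0$ for every central simple
$F$-algebra $A$ of exponent $2$. This proves Suslin's vanishing conjecture for
algebras of exponent $2$ and arbitrary index; the case of index $4$ is a
theorem of Rost. We also show that the $K$-theory of $A$ agrees $2$-locally
with its \'etale $K$-theory in degrees at least $2$, that $SK_2(A)=0$, and that
the unitary and spinor Whitehead groups vanish in exponent $2$. The proof
applies the Tate construction to the homotopy coniveau tower of $A$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The reduced Whitehead group of a central simple algebra $A$ over a field $F$ is
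the kernel $SK_1(A)$ of the reduced norm $\Nrd:K_1(A)\to F^*$. It vanishes if
$F$ has cohomological dimension at most $2$, and Platonov \cite{Pl} found
non-zero examples in cohomological dimension $4$. The expectation that it
vanishes in cohomological dimension $3$ goes back to Suslin \cite{Su91}, who
raised the question for algebras whose index is the square of a prime. The
conjecture is now stated for arbitrary index, and for the reduced unitary
Whitehead group as well; see for instance \cite{Pei}. (It is distinct from
Suslin's conjecture on the generic element of $SK_1$, for which see \cite{Gen}.)

One way to attack the conjecture is through invariants with values in degree
$4$ Galois cohomology. Rost showed that $SK_1$ of a biquaternion algebra embeds
in $H^4(F,\ZZ/2)$, which settles this case; see \cite{Me95} and
\cite[\S17]{KMRT}. Suslin \cite{Su91} and Kahn--Levine \cite{KL} constructed
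invariants for algebras of any index, but these are not known to be injective
in general.

A second way is to use the arithmetic of particular fields. Soman \cite{So}
treats henselian fields, and Bhaskhar \cite{Bh} treats algebras of odd prime
exponent $\ell\neq p$ over function fields of $p$-adic curves containing the
$\ell^2$-th roots of unity; further cases are in \cite{HT}. Pei \cite{Pei} has
recently proved the unitary statement for algebras of exponent $2$ over function
fields of $p$-adic curves, $p\neq2$. Over general fields the index is not
bounded in terms of the exponent, even in cohomological dimension $2$
\cite{Me91}.

In this paper we prove the conjecture in exponent $2$, with no condition on the
index. For every field $F$ of characteristic not $2$ with $\cd_2F\le3$, and every
central simple $F$-algebra $A$ of exponent $2$, we show that
\begin{equation}\label{eqn:Main}
SK_1(A)=0.
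\end{equation}
This applies, for example, to function fields of complex threefolds, of surfaces
over finite fields of odd characteristic, and of curves over $p$-adic or totally
imaginary number fields. We obtain \eqref{eqn:Main} together with a
Quillen--Lichtenbaum theorem for $A$ (Theorem~\ref{thm:Main}). As consequences,
$SK_2(A)=0$, which Kahn and Levine \cite{KL} proved for square-free index, and
the unitary and spinor Whitehead groups vanish in exponent $2$
(Corollaries~\ref{cor:SK2} and~\ref{cor:Herm}). The last statement extends Pei's
theorem to all the fields considered here.

Our argument does not construct an invariant. By a theorem of Kahn and Levine,
the layers of the homotopy coniveau tower for $K(A)$ are motivic complexes
$\ZZ_A(n)[2n]$, whose coefficient sheaf $\ZZ_A\subset\ZZ$ records the index of
$A$. We show that, when $\cd_2F\le3$, the failure of Galois descent in positive
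degrees comes entirely from the layer $n=1$. An involution on $A$ makes the
group $C_2$ of order two act on the tower, and this action on the layer $n=1$ is
by a sign. It follows that any failure of descent gives a non-zero class in
$\pi_{-1}$ of the Tate construction $(\tau_{\ge1}K(A))^{tC_2}$. But the homotopy
fixed point theorem of Berrick, Karoubi, Schlichting and {\O}stv{\ae}r
\cite{BKSO} embeds this homotopy group in an odd Witt group of $A$, which is zero.
Slices were used in the other direction, to compute Witt groups from motivic
cohomology, in the proof of Milnor's conjecture on quadratic forms by R\"ondigs
and {\O}stv{\ae}r \cite{RO}.

The involution is essential to this method. We prove nothing about algebras of
exponent greater than $2$, and for these the conjecture remains open in general.

\section{$K$-theory and $L$-theory of algebras with involution}

All fields have characteristic different from $2$, and $F_s$ denotes a separable
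closure of $F$. A spectrum is \emph{$n$-connective} if its homotopy groups vanish
in degrees $<n$. In this section we assume only that $\cd_2F<\infty$. In
particular, $-1$ is a sum of squares in $F$.

Let $\cC$ be a small stable $F$-linear $\infty$-category with an $F$-linear
duality. Its connective $K$-theory spectrum carries an action of $C_2$, and there
is a natural homotopy cartesian square
\[
\begin{array}{ccc}
GW(\cC)&\longrightarrow&L(\cC)\\
\downarrow&&\downarrow\\
K(\cC)^{hC_2}&\longrightarrow&K(\cC)^{tC_2},
\end{array}
\]
in which $\pi_iL(\cC)$ is Balmer's Witt group $W^{-i}(\cC)$. We refer to
\cite[Proposition 7.2, Theorem 7.6]{Sch} for dg categories and to \cite{CDH} for
$\infty$-categories. Let $J(\cC)$ be the common cofiber of the two vertical maps.
It has the following properties.
\begin{enumerate}
\item[(J1)] If $\cB\subset\cC$ is a thick subcategory stable under the duality,
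then $J(\cB)\to J(\cC)\to J(\cC/\cB)$ is a cofiber sequence.
\item[(J2)] If $\cC$ has a semi-orthogonal decomposition into two subcategories
which are exchanged by the duality, then $J(\cC)=0$.
\item[(J3)] If $Y$ is a smooth projective $F$-scheme, $\cL$ is a line bundle on
$Y$ and $n\in\ZZ$, then $J(\Perf(Y))=0$ for the duality
$\mathcal{H}om(-,\cL[n])$.
\end{enumerate}
Here (J1) and (J2) are the localization and additivity theorems
\cite[\S6]{Sch}, and (J3) is a case of \cite[Theorem 2.4]{BKSO}.

By an \emph{algebra with involution over $F$} we mean a finite-dimensional simple
$F$-algebra $A$ with an involution $\sigma$, such that $F$ is the fixed field of
$\sigma$ in the center $F'$ of $A$. Either $F'=F$ and $\sigma$ is of the first
kind, or $[F':F]=2$ and $\sigma$ is unitary. A central simple $F$-algebra has an
involution of the first kind exactly when its exponent is at most $2$
\cite[Theorem 3.1]{KMRT}. We need to extend (J3) to such algebras. We do so by
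means of semi-orthogonal decompositions, in the spirit of Xie's computation of
the Witt groups of quadrics \cite{Xie}.

\begin{lem}\label{lem:Dualities}
Let $(A,\sigma)$ be an algebra with involution over $F$. Two $F$-linear dualities
on $\Perf(A)$ which act on the center $F'$ as $\sigma$ does are equivalent up to
a shift.
\end{lem}

\begin{proof}
By Morita equivalence we may assume that $A$ is a division algebra. The
indecomposable objects of $\Perf(A)$ are the shifts of $A$. So, after a shift, a
duality preserves the category of finitely generated $A$-modules. As $\Perf(A)$
is the stable envelope of this additive category, the duality is determined by
its restriction. The restriction is given by an invertible bimodule with
involution. Choosing a non-zero symmetric or skew-symmetric element of this
bimodule identifies it with the duality of $\pm1$-hermitian forms for some
involution $\sigma'$ of $A$, which agrees with $\sigma$ on $F'$. By the
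Skolem--Noether theorem and Hilbert's Theorem 90,
$\sigma'=\mathrm{Int}(u)\circ\sigma$ with $\sigma(u)=\pm u$. Scaling by $u$ gives
the duality of $\pm1$-hermitian forms for $\sigma$. Finally, a shift by $2$
changes the sign.
\end{proof}

Call $\cC$ \emph{good} if $J(\cC\otimes_F\Perf(Y))=0$ for all $Y$, $\cL$ and $n$
as in (J3), the duality being the product duality. Thus $\Perf(F)$ is good.

\begin{lem}\label{lem:Good}
Suppose that $\cC$ is good.
\begin{enumerate}
\item If $Q$ is a quaternion algebra over $F$, there is a duality on $\Perf(Q)$
for which $\cC\otimes_F\Perf(Q)$ is good.
\item If $F'/F$ is a quadratic extension, there is a duality on $\Perf(F')$,
acting non-trivially on $F'$, for which $\cC\otimes_F\Perf(F')$ is good.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1), let $S$ be the conic of $Q$, with the duality
$\mathcal{H}om(-,\cO)$, and let $\cB=\langle\cO\rangle\simeq\Perf(F)$. This is an
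admissible subcategory, stable under the duality, and
$\Perf(S)/\cB\simeq\Perf(Q)$.

In case (2), let $S$ be the Weil restriction of $\PP^1_{F'}$, with the duality
$\mathcal{H}om(-,\cO(1,1))$, and let $\cB=\langle\cO,\cO(1,1)\rangle$. The
duality exchanges the two components of $\cB$. Over $F'$ we have the full
exceptional collection $\cO,\cO(1,0),\cO(0,1),\cO(1,1)$. Its two middle terms are
orthogonal, and they are exchanged both by the Galois group and by the duality.
Hence $\Perf(S)/\cB\simeq\Perf(F')$, and the induced duality acts non-trivially
on $F'$.

In both cases $\cC\otimes\Perf(S)$ is good, because
$\Perf(S)\otimes\Perf(Y)=\Perf(S\times Y)$. The category $\cC\otimes\cB$ is good,
by hypothesis in case (1) and by (J2) in case (2). Tensor products preserve
semi-orthogonal decompositions, so (J1) shows that $\cC\otimes(\Perf(S)/\cB)$ is
good.
\end{proof}

\begin{prop}\label{prop:HFP}
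Let $(A,\sigma)$ be an algebra with involution over $F$, of exponent at most $2$.
Then $J(\Perf(A))=0$, for the duality of hermitian forms and for that of
skew-hermitian forms.
\end{prop}

\begin{proof}
There is a central simple $F$-algebra $A_0$ of exponent at most $2$ such that $A$
is Brauer equivalent to $A_0\otimes_FF'$. Indeed, if $\sigma$ is unitary then the
corestriction of $A$ is split, and the sequence
\[
H^2(F,\ZZ/2)\to H^2(F',\ZZ/2)\to H^2(F,\ZZ/2)
\]
is exact. By Merkurjev's theorem \cite{Me81}, $A_0$ is Brauer equivalent to a
tensor product of quaternion algebras. Lemma~\ref{lem:Good} therefore gives a
duality on $\Perf(A)$, acting on $F'$ as $\sigma$ does, such that $J$ vanishes
for all its shifts. Now apply Lemma~\ref{lem:Dualities}.
\end{proof}

\begin{cor}\label{cor:Tate}
Let $A$ be a central division algebra over $F$ with an involution of the first
kind, and let $C_2$ act on $K(A)$ by the duality of hermitian forms. Then
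\[
\pi_{-1}\bigl((\tau_{\ge1}K(A))^{tC_2}\bigr)=0.
\]
\end{cor}

\begin{proof}
The fiber sequence $\tau_{\ge1}K(A)\to K(A)\to K_0(A)$ gives the exact sequence
\[
\pi_0(K(A)^{tC_2})\to\hat H^0(C_2,K_0(A))\to
\pi_{-1}\bigl((\tau_{\ge1}K(A))^{tC_2}\bigr)\to\pi_{-1}(K(A)^{tC_2}).
\]
The hermitian form $\langle1\rangle$ defines a class in $\pi_0(K(A)^{hC_2})$ which
maps to the generator of $K_0(A)=\ZZ$, so the first map is surjective. By
Proposition~\ref{prop:HFP}, the last group is $W^1(\Perf(A))$. It is zero, since
the odd Witt groups of the bounded derived category of an abelian category with
duality vanish \cite[Proposition 5.2]{BW}.
\end{proof}

\section{The homotopy coniveau tower with duality}

From now on all spectra, sheaves and complexes are localized at $2$. This does
not change the Tate construction of a bounded below spectrum
\cite[Lemma I.2.9]{NS}, so Corollary~\ref{cor:Tate} remains valid. In this
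section $F$ is perfect, and $A$ is a central division algebra over $F$ with an
involution of the first kind.

Let $\cS$ be the $\infty$-category of $\mathbb{A}^1$-invariant Nisnevich sheaves
of spectra on $\Sm/F$, and let $T=S^1\wedge\Gm$. Let $\cS_n\subset\cS$ be the
localizing subcategory generated by the suspension spectra of $T^{\wedge n}\wedge
Y_+$, for $Y\in\Sm/F$. We write $f_n:\cS\to\cS_n$ for the right adjoint of the
inclusion, and $s_n=\hocofib(f_{n+1}\to f_n)$. Let $\DM(F)$ be Voevodsky's
category of unbounded effective motivic complexes, and $\EM:\DM(F)\to\cS$ the
Eilenberg--MacLane functor. We evaluate objects of $\cS$ and $\DM(F)$ on field
extensions of $F$ by passing to the colimit.

Let $K^A\in\cS$ be the sheaf $Y\mapsto K(\cO_Y\otimes_FA)$. Let $\ZZ_A\subset\ZZ$
be the subsheaf given on connected $Y$ by
\[
\ZZ_A(Y)=\ind(A_{F(Y)})\cdot\ZZ .
\]
It is a homotopy invariant sheaf with transfers. We set
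$\ZZ_A(n)=\ZZ_A\otimes\ZZ(n)\in\DM(F)$.

\begin{theorem}[Levine, Kahn--Levine]\label{thm:KL}
Let $n\ge0$.
\begin{enumerate}
\item For every field $L\supset F$, the spectrum $f_nK^A(L)$ is $n$-connective.
\item There is an equivalence $s_nK^A\simeq\EM(\ZZ_A(n)[2n])$ in $\cS$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorem 7.1.1]{Le}, the tower $f_*K^A$ is the homotopy coniveau tower.
Thus $f_nK^A(L)$ is the realization of a simplicial spectrum whose $r$-th term is
the $K^A$-theory of $\Delta^r_L$ with supports of codimension at least $n$ in good
position. This term is $0$-connective, and it vanishes for $r<n$, which gives
(1). Part (2) is proved in \cite{KL}; see also \cite[Theorem 5.13]{ENY}.
\end{proof}

We abbreviate $f_nK^A$ and $s_nK^A$ to $f_n$ and $s_n$. As $f_0=K^A$ and $s_0(L)$
is discrete, the theorem gives identifications
\begin{equation}\label{eqn:Low}
f_1(L)=\tau_{\ge1}K(A_L),\qquad \pi_1s_1(L)=K_1(A_L),
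\end{equation}
which are natural in $L$.

The duality of hermitian forms defines an action of $C_2$ on $K^A$. By
functoriality, $C_2$ acts on the whole tower, and the identifications
\eqref{eqn:Low} are equivariant. Let $\ZZ^-$ denote the sign representation of
$C_2$.

\begin{prop}\label{prop:Sign}
There is an equivalence $s_1\simeq\EM(\ZZ_A(1)[2]\otimes\ZZ^-)$ of objects of $\cS$
with $C_2$-action, where $C_2$ acts trivially on $\ZZ_A(1)$.
\end{prop}

\begin{proof}
We first show that the space of automorphisms of $s_1$ is discrete. Give $\cS$
its homotopy $t$-structure. Give $\cS_1$ the $t$-structure whose connective part
is generated under colimits and extensions by the objects $T\wedge Y_+$. Consider
the $T$-loops functor
\[
\Omega_T:\cS_1\to\cS .
\]
By the choice of generators, it is conservative and preserves coconnective
objects. It commutes with colimits. The objects $\Omega_T(T\wedge
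Y_+)=\Omega_{\Gm}(\Gm\wedge Y_+)$ are connective, because suspension spectra are
connective \cite{Mo05} and $\Omega_{\Gm}$ is $t$-exact \cite[\S4.3]{Mo04}. Hence
$\Omega_T$ is $t$-exact. A conservative $t$-exact functor detects membership in
the heart, and is faithful on the heart.

By Theorem~\ref{thm:KL} and the cancellation theorem \cite{Vo10}, we have
$\Omega_Ts_1\simeq\EM(\ZZ_A)$. So $s_1$ lies in the heart of $\cS_1$. Its space of
automorphisms is therefore discrete, and is a subgroup of the group of
automorphisms of the sheaf $\ZZ_A$.

Every endomorphism of $\ZZ_A$ is a scalar. Indeed, it acts by a scalar on each
connected $Y$ over which $A$ splits; taking products shows that this scalar is
independent of $Y$; and $\ZZ_A(U)\to\ZZ_A(U\times Y)$ is injective for all $U$.
Thus the generator of $C_2$ acts on $s_1$ by $+1$ or by $-1$, and this sign
determines the action up to equivalence. On $\pi_1s_1(F_s)=K_1(F_s)$ the duality
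acts by inversion, and this group has elements of order $4$. So the sign is $-1$.
\end{proof}

\section{Galois descent and the comparison map}

\subsection{The descent fiber}
Suppose that $\cd_2F\le3$. For a presheaf of spectra $E$ on the small \'etale
site of $F$, let $E^\et$ be the associated hypersheaf. There is a descent
spectral sequence
\begin{equation}\label{eqn:Descent}
H^p(F,\pi_qE(F_s))\Longrightarrow\pi_{q-p}E^\et(F).
\end{equation}
The coefficients are $\ZZ_{(2)}$-modules, so the terms with $p>4$ vanish and the
spectral sequence converges strongly.

\begin{defn}
The \emph{descent fiber} of $E$ is $D(E):=\hofib(E(F)\to E^\et(F))$. For
$M\in\DM(F)$, we define the complex of abelian groups $D(M)$ in the same way.
\end{defn}

The functor $D$ is exact, and $D(\EM(M))$ is the Eilenberg--MacLane spectrum of
$D(M)$, naturally in $M$. If $E(F)$ and $E(F_s)$ are $n$-connective, then $D(E)$ is
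$(n-5)$-connective, by \eqref{eqn:Descent}.

We use Voevodsky's theorem \cite{Vo03} in the following forms. On smooth schemes,
$\ZZ/2(n)\simeq\tau_{\le n}R\epsilon_*\mu_2^{\otimes n}$, where $\epsilon$ is the
change from the \'etale to the Zariski topology. For a field $L$ one has
$H^n(L,\QZ(n))=K_n^M(L)\otimes\QZ$, and $H^{n+1}(L,\ZZ/2)$ injects into
$H^{n+1}(L,\QZ(n))$. Finally, $H^i(L,\ZZ(n))\to H^i_\et(L,\ZZ(n))$ is bijective for
$i\le n+1$.

For $i\ge n+1$ we have $H^i(F,\ZZ(n))=0$, and for $i\ge n+2$ we have
$H^i_\et(F,\ZZ(n))=H^{i-1}(F,\QZ(n))$. Since $\cd_2F\le 3$, it follows that
\begin{equation}\label{eqn:BL}
D(\ZZ(n))=0\ \text{ for }n\ge3,\qquad \pi_jD(\ZZ(2)[4])=0\ \text{ for }j\ge0 .
\end{equation}

\subsection{The Whitehead groups}
Let $(A,\sigma)$ be a division algebra with involution over $F$, with $\sigma$
unitary or symplectic. Let $\Sigma\subset A^*$ be the subgroup generated by the
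symmetric elements and the commutators. Set
\[
\Sigma'=
\begin{cases}
\{x\in A^*\mid\Nrd(x)\in F^*\}&\text{if $\sigma$ is unitary,}\\
\{x\in A^*\mid\Nrd(x)\in F^{*2}\}&\text{if $\sigma$ is symplectic.}
\end{cases}
\]
The quotient $\Sigma'/\Sigma$ is the \emph{reduced unitary Whitehead group}
$USK_1(A,\sigma)$ in the first case, and the \emph{spinor Whitehead group}
$K_1\mathrm{Spin}(A)$ in the second. These groups arise in the Kneser--Tits
problem for the types ${}^2A_n$ and $D_n$; see \cite{Ya}, \cite{MY} and
\cite[\S17]{KMRT}.

\subsection{The comparison map}
For a central simple $F$-algebra $A$, we put $K^\et_i(A)=\pi_iE^\et(F)$, where
$E(L)=K(A_L)$. Recall that these groups are localized at $2$. The following is
the main theorem of the paper.

\begin{theorem}\label{thm:Main}
Let $F$ be a field of characteristic not $2$ with $\cd_2F\le3$, and let $A$ be a
central simple $F$-algebra of exponent at most $2$. Then $SK_1(A)=0$. Moreover,
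the comparison map
\[
K_i(A)\otimes\ZZ_{(2)}\to K_i^\et(A)
\]
is bijective for $i\ge2$ and injective for $i=1$.
\end{theorem}

\begin{cor}\label{cor:SK2}
For $F$ and $A$ as in Theorem~\ref{thm:Main}, the reduced norm $K_2(A)\to K_2(F)$
is injective; that is, $SK_2(A)=0$.
\end{cor}

\begin{cor}\label{cor:Herm}
Let $F$ be as in Theorem~\ref{thm:Main}, and let $(A,\sigma)$ be a division algebra
with involution over $F$, of exponent $2$. If $\sigma$ is unitary, then
$USK_1(A,\sigma)=0$. If $\sigma$ is symplectic, then $K_1\mathrm{Spin}(A)=0$.
\end{cor}

The groups $SK_i(A)$ are killed by the index of $A$, which is a power of $2$, so
nothing is lost by localizing them. For a finite purely inseparable extension of
$F$, both composites of restriction and transfer on the $K$-groups of $A$ are
multiplication by the degree, which is odd. So in proving Theorem~\ref{thm:Main}
and Corollary~\ref{cor:SK2} we may replace $F$ by its perfect closure. We may
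also replace $A$ by the underlying division algebra.

The next section reduces the theorem to a statement on the layer $s_1$, and
Section~\ref{sec:One} proves that statement. Corollary~\ref{cor:Herm} is proved in
Section~\ref{sec:Herm}.

\section{Conics and reduction to weight one}

In this section and the next, $F$ is perfect with $\cd_2F\le3$, and $A$ is a
central division algebra over $F$ with an involution of the first kind. Our aim
here is the following result.

\begin{prop}\label{prop:High}
For $n\ge2$, the map $\ZZ_A(n)(F)\to\ZZ(n)(F)$ is a quasi-isomorphism.
\end{prop}

We split $A$ one quaternion factor at a time. The same kind of induction on
symbols gives Suslin's theorem that the reduced norm is surjective in
cohomological dimension $2$ \cite{Su85}.

Let $C$ be a smooth conic over $F$. The structure map and its transpose give maps
\[
\ZZ(1)[2]\to M(C)\to\ZZ ,
\]
as in the study of Rost motives in \cite{Vo03}. There are no non-zero maps from
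$\ZZ(1)$ to a shift of $\ZZ$, so the composite has an essentially unique
null-homotopy. Let $N_C\in\DM(F)$ be the total cofiber of the sequence. It vanishes
over every field over which $C\cong\PP^1$.

\begin{lem}\label{lem:Conic}
Let $L/F$ be a finitely generated extension, and let $n\ge 2$ satisfy
$\cd_2L\le n+1$. Then $N_C(n)(L)=0$.
\end{lem}

\begin{proof}
Let $L'/L$ be an extension of degree at most $2$ with $C_{L'}\cong\PP^1$. By a
transfer argument, the cohomology of $N_C(n)(L)$ is killed by $2$, so it suffices
to prove the vanishing with $\ZZ/2$-coefficients. By duality for $M(C)$, we must
show that
\begin{equation}\label{eqn:Conic}
R\Gamma(L,\ZZ/2(n+1))\to R\Gamma(C_L,\ZZ/2(n+1))\to R\Gamma(L,\ZZ/2(n))[-2]
\end{equation}
is a fiber sequence. This sequence maps to the corresponding sequence in \'etale
cohomology, which is a fiber sequence because $N_C$ vanishes \'etale locally. As
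$H^{n+3}(L,\ZZ/2)=0$, the \'etale sequence remains a fiber sequence after applying
the cohomological truncation $\tau_{\le n+2}$. So it is enough to show that each
term of \eqref{eqn:Conic} is $\tau_{\le n+2}$ of its \'etale version.

For the third term this is Voevodsky's theorem. For the first, we use in addition
that $H^{n+2}(L,\ZZ/2)=0$. The middle term has no cohomology in degrees $>n+2$, and
it agrees with \'etale cohomology in degrees $\le n+1$. In degree $n+2$ there is an
exact sequence
\[
0\to H^{n+2}(C_L,\ZZ/2(n+1))\to H^{n+2}_\et(C_L,\ZZ/2)\to H^{n+2}(L(C),\ZZ/2),
\]
and we must show that the last map is zero. Its target injects into
$H^{n+2}(L(C),\QZ(n+1))$, so it suffices to prove the vanishing of
\[
r:H^{n+2}_\et(C_L,\QZ(n+1))\to H^{n+2}(L(C),\QZ(n+1)).
\]
Since $\cd_2L\le n+1$, the Hochschild--Serre spectral sequence identifies the
source of $r$ with $H^n(L,\QZ(n))=K^M_n(L)\otimes\QZ$. So the image of $r$ is
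divisible. On $C_{L'}\cong\PP^1_{L'}$, every class of degree $n+2$ is supported at
a rational point, and hence vanishes generically. So the image of $r$ is also
killed by $2$, and $r=0$.
\end{proof}

\begin{lem}\label{lem:Tensor}
For all $M\in\DM(F)$ and $n\ge2$, we have $(M\otimes N_C)(n)(F)=0$. That is, there
is a fiber sequence
\[
M(n+1)(F)[2]\to(M\otimes M(C))(n)(F)\to M(n)(F).
\]
\end{lem}

\begin{proof}
The objects $M$ with this property form a localizing subcategory. The exponential
characteristic is invertible in our coefficients, so $\DM(F)$ is generated by the
motives of smooth projective varieties; see \cite{Bo} for positive characteristic.
Let $Y$ be such a variety, of dimension $d$. By duality,
\[
(M(Y)\otimes N_C)(n)(F)=R\Gamma(Y,N_C(n+d))[2d].
\]
By purity and cancellation, a point $y\in Y$ of dimension $e$ contributes a shift
of $N_C(n+e)(F(y))$ to the coniveau spectral sequence of the right-hand side. As
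$\cd_2F(y)\le3+e\le(n+e)+1$, this contribution vanishes by Lemma~\ref{lem:Conic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:High}]
By Merkurjev's theorem, there are conics $C_1,\dots,C_m$ such that $A$ splits over
every field over which $Y=C_1\times\dots\times C_m$ has a point. Set
\[
M_j=(\ZZ/\ZZ_A)\otimes M(C_1)\otimes\dots\otimes M(C_j),\qquad 0\le j\le m.
\]
We prove by descending induction on $j$ that $M_j(n)(F)=0$ for all $n\ge2$. The
case $j=0$ is the proposition.

Let $p:Y\to\Spec F$ be the structure map. The restriction $p^*(\ZZ/\ZZ_A)$ to
$\Sm/Y$ is the zero sheaf. The smooth projection formula \cite{CD} gives
$M_m=p_\sharp p^*(\ZZ/\ZZ_A)=0$.

Assume the assertion for some $j\ge1$, and let $n\ge 2$. Lemma~\ref{lem:Tensor},
applied repeatedly with $M=M_{j-1}$ and $C=C_j$, gives
\[
M_{j-1}(n)(F)\simeq M_{j-1}(n+k)(F)[3k]\qquad\text{for all }k\ge0.
\]
The complexes $M_{j-1}$ and $\ZZ(w)[w]$ have no cohomology sheaves in positive
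degrees, and the tensor product is right $t$-exact. So $M_{j-1}(w)(F)$ has no
cohomology in degrees $>w$. Hence $M_{j-1}(n)(F)$ has no cohomology in degrees
$>n-2k$. As $k$ is arbitrary, it is zero.
\end{proof}

The projection formula shows in the same way that $\ZZ_A(n)(L)\simeq\ZZ(n)(L)$ for
all $n\ge0$, if $L/F$ is a finite splitting field of $A$. Therefore
\begin{equation}\label{eqn:EtSlices}
s_n^\et(F)\simeq R\Gamma_\et(F,\ZZ(n))[2n]\qquad\text{for all }n\ge0 .
\end{equation}

\begin{cor}\label{cor:Reduction}
\leavevmode
\begin{enumerate}
\item The maps $D(K^A)\leftarrow D(f_1)\to D(s_1)$ induce isomorphisms on $\pi_j$
for $j\ge1$.
\item The edge map $K_1^\et(A)\to K_1(A_{F_s})$ is injective.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition~\ref{prop:High} and \eqref{eqn:EtSlices}, we have $D(s_n)\simeq
D(\ZZ(n)[2n])$ for $n\ge2$. By \eqref{eqn:BL}, this gives $D(f_3)\simeq D(f_n)$ for
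all $n\ge3$. Since $D(f_n)$ is $(n-5)$-connective, $D(f_3)=0$. Hence
$D(f_2)\simeq D(s_2)$, which has no homotopy in degrees $\ge0$ by \eqref{eqn:BL}.
The same holds for $D(s_0)$, the fiber of $\ZZ_A(F)\to R\Gamma_\et(F,\ZZ)$. Part
(1) now follows from the long exact sequences of $f_2\to f_1\to s_1$ and
$f_1\to K^A\to s_0$.

For (2), note that $f_3^\et(F)\simeq f_3(F)$ is $3$-connective, that
$\pi_1s_2^\et(F)=H^3_\et(F,\ZZ(2))=0$, and that $s_0^\et(F)$ has no homotopy in
positive degrees. So $K_1^\et(A)=\pi_1f_1^\et(F)$ injects into $\pi_1s_1^\et(F)$.
The latter group is $H^0(F,\Gm)$, which injects into $\pi_1s_1(F_s)=K_1(A_{F_s})$.
\end{proof}

\section{The case of weight one}\label{sec:One}

Consider the complexes of abelian groups
\[
P=\ZZ_A(1)(F)[2],\qquad P'=\tau_{\ge1}D(\ZZ_A(1)[2]),
\]
with homological indexing, and the natural map $\iota:P'\to P$. By
\eqref{eqn:EtSlices}, the \'etale version of $P$ is $R\Gamma_\et(F,\Gm)[1]$, which
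has no homotopy in degrees $\ge2$. The map $K_1(A)\to K_1(A_{F_s})$ is the reduced
norm. So \eqref{eqn:Low} gives
\begin{equation}\label{eqn:P}
\pi_1P'=SK_1(A)\subset K_1(A)=\pi_1P,\qquad \pi_jP'=\pi_jP\ \text{ for }j\ge2 .
\end{equation}
All the groups $\pi_jP'$ are killed by $\ind(A)$. This follows by a transfer
argument, since they vanish over a maximal subfield of $A$.

\begin{prop}\label{prop:One}
We have $P'=0$. In other words, $SK_1(A)=0$, and $H^i(F,\ZZ_A(1))=0$ for $i\le0$.
\end{prop}

\begin{proof}
We have the commutative diagram of spectra with $C_2$-action
\[
\begin{array}{ccc}
\tau_{\ge1}D(f_1)&\longrightarrow&f_1(F)\\
\downarrow&&\downarrow\\
\tau_{\ge1}D(s_1)&\longrightarrow&s_1(F).
\end{array}
\]
The left vertical map is an equivalence, by Corollary~\ref{cor:Reduction}(1). By
Proposition~\ref{prop:Sign}, the bottom map is $\iota\otimes\ZZ^-$. Thus
$\iota\otimes\ZZ^-$ factors equivariantly through $f_1(F)=\tau_{\ge1}K(A)$. By
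Corollary~\ref{cor:Tate}, the map
\begin{equation}\label{eqn:Zero}
\pi_{-1}\bigl((P'\otimes\ZZ^-)^{tC_2}\bigr)\to
\pi_{-1}\bigl((P\otimes\ZZ^-)^{tC_2}\bigr)
\end{equation}
is zero.

Fix $j\ge1$, and put $H'=\pi_jP'$ and $H=\pi_jP$. A complex of abelian groups is
quasi-isomorphic to the sum of its shifted homology groups. So there are maps
$H'[j]\to P'$ and $P\to H[j]$ in the derived category which induce the identity on
$\pi_j$. Their composite with $\iota$ is the shift of the inclusion $H'\subset H$.
Tensor these maps with $\ZZ^-$ and apply the Tate construction. Since
\eqref{eqn:Zero} is zero, so is the map
\[
\hat H^{j+1}(C_2,H'\otimes\ZZ^-)\to\hat H^{j+1}(C_2,H\otimes\ZZ^-)
\]
induced by the inclusion.

If $j$ is odd, this map is the inclusion of the $2$-torsion subgroup of $H'$ in
that of $H$. So $H'$ has no element of order $2$. If $j$ is even, then $H'=H$ by
\eqref{eqn:P}, and the map is the identity of $H'/2H'$. So $H'=2H'$. As $H'$ is
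killed by a power of $2$, it is zero in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The vanishing of $SK_1(A)$ is part of Proposition~\ref{prop:One}. By that
proposition and Corollary~\ref{cor:Reduction}(1), we have $\pi_jD(K^A)=0$ for
$j\ge1$. This is the assertion on the comparison map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SK2}]
Let $X$ be the Severi--Brauer variety of $A$, and let $L$ be $F$ or $F(X)$. Then
$\pi_js_1(L)=0$ for $j\ge2$. For $F$ this is Proposition~\ref{prop:One}, and for
$F(X)$ it holds because $A$ splits. Hence
$K_2(A_L)\cong\pi_2f_2(L)\cong H^2(L,\ZZ_A(2))$. The last group maps isomorphically
to $H^2(L,\ZZ(2))=K_2(L)$, by Proposition~\ref{prop:High} when $L=F$. These
isomorphisms commute with restriction from $F$ to $F(X)$.

By Suslin \cite{Su87}, the map $K_2(F)\to K_2(F(X))$ is injective, and its
composite with the reduced norm is the restriction map $K_2(A)\to K_2(A_{F(X)})$,
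followed by the Morita isomorphism. By the first fact and the isomorphisms above,
this restriction map is injective. By the second, so is the reduced norm.
\end{proof}

\section{The unitary and spinor Whitehead groups}\label{sec:Herm}

Let $F$ and $(A,\sigma)$ be as in Corollary~\ref{cor:Herm}. For a field $L\supset F$,
put $A_L=A\otimes_FL$ and $E(L)=K(A_L)$. Let $G(L)$ be the Grothendieck--Witt
spectrum of skew-hermitian forms over $(A_L,\sigma)$. Both spectra are localized at
$2$. We have the hyperbolic map $h:E\to G$ and the forgetful map $\varphi:G\to E$.
Choose $A_0$ as in the proof of Proposition~\ref{prop:HFP}, and let $X$ be its
Severi--Brauer variety.

\begin{lem}\label{lem:GW1}
The map $\pi_1G(F)\to\pi_1G^\et(F)$ is injective.
\end{lem}

\begin{proof}
On the small \'etale site of $F$ we have $G\simeq E^{hC_2}$. This follows from
Proposition~\ref{prop:HFP} if the center of $A_L$ is a field, and from (J2)
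otherwise. Let $B$ be the fiber of $E\to E^\et$. Theorem~\ref{thm:Main}, applied
over each factor of the center of $A_L$, shows that $B(L)$ has no homotopy in
positive degrees, for every finite separable $L/F$. The same then holds for
$B(L)^{hC_2}$.

Homotopy fixed points commute with filtered colimits of uniformly bounded above
spectra. Since $B$ has zero stalk, so does $B^{hC_2}$. As $(E^\et)^{hC_2}$ is a
hypersheaf, it is therefore equal to $G^\et$. Thus $D(G)\simeq B(F)^{hC_2}$, and
$\pi_1D(G)=0$.
\end{proof}

\begin{lem}\label{lem:GW2}
The map $\pi_1G^\et(F)\to\pi_1G^\et(F(X))$ is injective.
\end{lem}

\begin{proof}
Put $G_q=\pi_qG(F_s)$ and $E_q=\pi_qE(F_s)$. The spectrum $G(F_s)$ is $K(F_s)$ if
$\sigma$ is unitary. If $\sigma$ is symplectic, it is the Grothendieck--Witt
spectrum of symmetric forms over $F_s$. By the theorems of Suslin \cite{Su84} and
Karoubi \cite{Ka}, for $q\ge1$ the group $G_q$ is uniquely divisible modulo its
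torsion subgroup, and the torsion subgroups are as follows.
\[
\begin{array}{c|ccccc}
q&1&2&3&4&5\\ \hline
\sigma\text{ unitary}&\QZ&0&\QZ&0&\QZ\\
\sigma\text{ symplectic}&\ZZ/2&\ZZ/2&\QZ&0&0
\end{array}
\]
The spectral sequence \eqref{eqn:Descent} filters $\pi_1G^\et(F)$, and the $p$-th
graded piece is a subquotient of $H^p(F,G_{p+1})$. These groups vanish for $p\ge3$.

We claim that the piece with $p=2$ vanishes as well. The torsion subgroup of
$K_3(F_s)$ is $\QZ(2)$, and duality acts trivially on it. On $E_3$, the composite
$\varphi h$ is the sum of the identity and the duality. So $\varphi$ maps the
torsion of $G_3$ onto $\QZ(2)$, embedded diagonally in
$E_3=K_3(F_s)\oplus K_3(F_s)$ in the unitary case. Hence the torsion of $G_3$ is
isomorphic to $\QZ(2)$ as a Galois module, and
$H^2(F,G_3)\cong K_2(F)\otimes\QZ$ is divisible. On $G_3$, the composite $h\varphi$
is multiplication by the class of the hyperbolic plane over $F_s$, that is, by
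$2$. It follows that
\[
h:H^2(F,E_3)\to H^2(F,G_3)
\]
is surjective. No non-zero differential leaves either of these two groups, since
$E_4$ and $G_4$ are uniquely divisible. The contribution of $H^2(F,E_3)$ to
$\pi_1E^\et(F)$ is zero, by Corollary~\ref{cor:Reduction}(2) applied over the
perfect closure of the center of $A$. The claim follows by naturality.

The pieces with $p=0$ and $p=1$ are subgroups of $H^0(F,G_1)$ and $H^1(F,G_2)$, and
the same is true over $F(X)$. The group $G_1$ injects into its counterpart over
$F(X)$. The group $H^1(F,G_2)$ is $0$ or $F^*/F^{*2}$, so it does too, because $F$
is algebraically closed in $F(X)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Herm}]
Let $x\in\Sigma'$. The group $\pi_1G(F)$ is the abelianization of the stable
unitary group $U_\infty$ of hyperbolic skew-hermitian forms, localized at $2$. The
element $h(x)$ is the class of the automorphism
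$\mathrm{diag}(x,\sigma(x)^{-1})$ of the hyperbolic plane.

We first check that $h(x)$ vanishes over $F(X)$. There $A$ splits, and Morita
equivalence takes the class of $x$ to $\Nrd(x)$. If $\sigma$ is unitary, then
$\Nrd(x)=a\in F^*$, and $\mathrm{diag}(a,a^{-1})$ lies in the perfect subgroup
$SL_2(F(X))$ of the unitary group. If $\sigma$ is symplectic, then $\Nrd(x)=a^2$
with $a\in F^*$. As $h$ is invariant under the duality, $h(a)=h(a^{-1})$, and so
$h(a^2)=0$. By Lemmas~\ref{lem:GW1} and~\ref{lem:GW2}, we conclude in both cases
that $h(x)=0$ in $\pi_1G(F)$.

Wall's spinor norm \cite{Wa} is a homomorphism $U_\infty\to A^*/\Sigma$ which takes
$\mathrm{diag}(x,\sigma(x)^{-1})$ to the class of $x^{\pm1}$, the sign depending on
conventions. Hence $x^m\in\Sigma$ for some odd integer $m$. On the other hand,
$x^{\deg A}$ is congruent to $\Nrd(x)$ modulo commutators, and
$\Nrd(x)\in F^*\subset\Sigma$. Since $\deg A$ is a power of $2$, we obtain
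$x\in\Sigma$.
\end{proof}

\end{document}
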